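\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\bbr}{\mathbb{R}}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\low}{\mathrm{low}}
\newcommand{\high}{\mathrm{high}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[A Howe--Moore estimate of every order]{A Howe--Moore estimate of every order and a related density theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the exponential decay of $K$-finite matrix coefficients of a semisimple Lie group extends to correlations of every order, for every probability preserving action with strong spectral gap. As in order two, the bound involves only Lebesgue norms and dimensions of $K$-spans. It follows that a lattice-periodic measurable set of density $\ep$ in the symmetric space contains a congruent copy of every $k$-point configuration with mutual distances at least $C\log(1/\ep)$, provided the lattice is irreducible. The main tool is a paraproduct decomposition adapted to a rotation about one of the points.
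\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Howe and Moore \cite{HM}, every ergodic action of a connected noncompact simple Lie group with finite centre is mixing. Marcus \cite{Marcus} proved that the horocycle flow is mixing of all orders, and Mozes \cite{Mozes} proved the same for every mixing action of a semisimple group with finite centre. In order two there is also a quantitative theory, developed in \cite{Cowling}, \cite{CHH}, \cite{HT}, \cite{Oh} and elsewhere, which we now recall.

Let $G$ be a connected semisimple Lie group with finite centre and no compact factors, and let $K$ be a maximal compact subgroup. We give $X=G/K$ the metric $d$ defined by the Killing form, and put $o=eK$. Let $G$ act measurably on a standard probability space $(\Omega,\mu)$, preserving $\mu$. We write $gf=f\circ g^{-1}$, and denote by $d_K(f)$ the dimension of the linear span of $Kf$. The function $f$ is \emph{$K$-finite} if $d_K(f)<\infty$. The action has \emph{strong spectral gap} if no simple factor of $G$ has almost invariant vectors in $L^2_0(\Omega)$.

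\medskip
{\noindent\bf Theorem A.} (See \cite[Section 1.1]{BEG} and \cite[Section 4]{Gor}.)
{\it If the action has strong spectral gap, then there are $C_0\ge1$ and $\de\in(0,1]$ such that
\begin{equation}\label{eA}
\Big|\int gf_1\cdot f_2-\int f_1\int f_2\Big|\le C_0e^{-\de\, d(go,o)}\prod_{l=1}^2d_K(f_l)^{1/2}\|f_l\|_2
\end{equation}
for all $g\in G$ and all $K$-finite $f_1,f_2\in L^2(\Omega)$. This applies to $\Omega=\Gamma\backslash G$ for every irreducible lattice $\Gamma$. If $G$ is simple of real rank at least two, then \eqref{eA} holds for all ergodic actions, with $C_0$ and $\de$ depending only on $G$.}
\medskip

Konstantoulas \cite[Section 1]{Kon} raised the problem of finding a quantitative form of Mozes's theorem which matches the theory in order two. He obtained a bound for elements of a Weyl chamber in certain semidirect products and higher rank groups. It holds for $K$-finite functions of bounded spectral support, and it grows with the size of that support. Bj\"orklund, Einsiedler and Gorodnik \cite{BEG} proved exponential mixing of all orders on homogeneous spaces for arbitrary group elements, with Sobolev norms of high order. Recently Wang \cite{Wang} obtained explicit rates along split Cartan subgroups, with explicit H\"older or partial Sobolev norms.

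All of these estimates need some control of the functions in noncompact directions, whereas \eqref{eA} needs none. For example, \eqref{eA} is uniform over the indicator functions of all $K$-invariant sets. To our knowledge no such uniformity was known for three functions, even without a rate. Our main result extends \eqref{eA} to every order.

\begin{thm}\label{t1}
There is $\kappa_0=\kappa_0(G)>0$ with the following property. Suppose that the action satisfies \eqref{eA}. Let $k\ge2$, let $g_1,\dots,g_k\in G$, and put $R=\min_{l\ne l'}d(g_lo,g_{l'}o)$. Then, for all $K$-finite $f_1,\dots,f_k\in L^k(\Omega)$,
\begin{equation}\label{emain}
\Big|\int\prod_{l=1}^kg_lf_l-\prod_{l=1}^k\int f_l\Big|\le Ce^{-(\kappa_0\de)^{k-1}R}\prod_{l=1}^kd_K(f_l)^{1/2}\|f_l\|_k,
\end{equation}
where $C$ depends only on $G$, $k$, $C_0$ and $\de$.
\end{thm}

\begin{rmk}
The norm $L^k$ cannot be replaced by $L^p$ with $p<k$; see the Appendix. We make no claim that the rate is sharp. For smooth functions and elements of a split Cartan subgroup, the rates in \cite{Wang} depend on $k$ more favourably.
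\end{rmk}

Theorem~\ref{t1} has a consequence in geometric Ramsey theory. Bourgain \cite{Bour} proved that a set of positive upper density in $\bbr^m$ contains a congruent copy of every large dilate of a nondegenerate simplex with $m$ vertices. The threshold there depends on the set, and the statement fails for arithmetic progressions. For a lattice in $G$, it was shown in \cite[Section 1.2]{BEG} that all well separated configurations occur in a small neighbourhood of the lattice. In the symmetric space we can replace such neighbourhoods by arbitrary periodic measurable sets.

\begin{thm}\label{t2}
Let $\Gamma$ be an irreducible lattice in $G$ and let $k\ge2$. There is $C>0$ such that the following holds for every $\ep\in(0,\frac12)$. If $E\subset X$ is measurable and $\Gamma$-invariant with $\vol(\Gamma\backslash E)\ge\ep\vol(\Gamma\backslash X)$, and if $x_1,\dots,x_k\in X$ satisfy
$$
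\min_{l\ne l'}d(x_l,x_{l'})\ge C\log(1/\ep),
$$
then $gx_1,\dots,gx_k\in E$ for some $g\in G$. If $G$ is simple of real rank at least two, then $C$ does not depend on $\Gamma$.
\end{thm}

No nondegeneracy is assumed, and $k$ may exceed the dimension. In particular $E$ contains geodesic progressions of length $k$ with every step above the threshold. The order $\log(1/\ep)$ is optimal.

We prove Theorem~\ref{t1} by induction on $k$, and for this we need a class of functions which is stable under truncation. For $x\in X$, let $K_x$ be its stabilizer and let $\fg=\fk_x\oplus\fp_x$ be the corresponding Cartan decomposition. Let $|\cdot|_x$ be the norm on $\fg$ obtained from the Killing form by changing its sign on $\fk_x$. A \emph{character at $x$} is a real linear functional $\chi$ on $\fg$ which vanishes on $[\fk_x,\fk_x]\oplus\fp_x$. For $Y\in\fg$ we set
$$
Yf=\frac{d}{dt}\Big|_{t=0}e^{tY}f,\qquad Y^\chi f=Yf-i\chi(Y)f,\qquad N_{x,\chi}(f)=\Big(\sum_W\|W^\chi f\|_2^2\Big)^{1/2},
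$$
where $W$ runs over an orthonormal basis of $\fk_x$. Derivatives are taken in $L^2$, and $N_{x,\chi}(f)=\infty$ if they do not exist. Characters are needed only when $K$ has infinite centre, since then $d_K(f)$ does not control the weight of $f$.

\begin{thm}\label{t3}
There is $\kappa=\kappa(G)>0$ with the following property. Suppose that the action satisfies \eqref{eA}, let $k\ge2$, and put $\de_k=(\kappa\de)^{k-1}$. Let $x_1,\dots,x_k\in X$ have mutual distances at least $R$, let $\chi_l$ be a character at $x_l$, and let $A\ge1$. If $\|f_l\|_\infty\le1$ and $N_{x_l,\chi_l}(f_l)\le A$ for all $l$, then
\begin{equation}\label{etech}
\Big|\int\prod_{l=1}^kf_l-\prod_{l=1}^k\int f_l\Big|\le CAe^{-\de_kR},
\end{equation}
where $C$ depends only on $G$, $k$, $C_0$ and $\de$.
\end{thm}

The difficulty is that the $f_l$ may oscillate at arbitrarily high frequencies, and a high frequency alone gives no gain. For instance, if $x_2$ is the midpoint of $x_1$ and $x_3$ in the hyperboloid model of the hyperbolic plane, then $x_1+x_3=cx_2$ for some $c$, and
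$$
e^{i\xi\cdot gx_1}\,e^{-ic\xi\cdot gx_2}\,e^{i\xi\cdot gx_3}=1\qquad\text{for all }g\text{ and }\xi.
$$
So one cannot reduce to the smooth case by a local smoothing inequality.

Instead we rotate about $x_k$ through an angle so small that each of the other functions moves by a controlled number of its wavelengths. The Cauchy--Schwarz inequality removes $f_k$ and replaces the other functions by multiplicative derivatives. These are still regular along the stabilizers, so the induction hypothesis applies to them. This gains a factor $e^{-cR}$ at each scale. To sum over infinitely many scales, we use \eqref{eA} to upgrade the estimate to one with two $L^2$ norms, and then apply orthogonality.

Induction on the order by averaging along a one-parameter subgroup goes back to \cite{Marcus} and \cite{Mozes}, and was made quantitative in \cite{BEG}. Multiplicative derivatives over short shifts, combined with sublevel set estimates, are used for Sobolev smoothing inequalities in \cite{Christ}, \cite{CDR} and \cite{HZ}. The principle that regularity along $K$ keeps a spectral measure away from hyperplanes underlies the proof of \eqref{eA} in \cite{HT}. Our grouping of the scales is the classical paraproduct decomposition.

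Theorems~\ref{t1} and~\ref{t2} are deduced from Theorem~\ref{t3} in Section~\ref{s2}. Section~\ref{s3} reduces Theorem~\ref{t3} to estimates for two terms $\Lambda_\low$ and $\Lambda_\high$, which are treated in Sections~\ref{s4} and~\ref{s5}.

\medskip
{\noindent\bf Notations.}
We put $n=\dim G\ge3$ and $\gamma=\de/(n+1)$. Constants implied by $\lesssim$ and $O(\cdot)$ depend only on $G$, $k$, $C_0$ and $\de$. When the point $x$ is understood, $Y=Y^\fk+Y^\fp$ is the Cartan decomposition of $Y$ at $x$. The operator norm for $|\cdot|_x$ is written $\|\cdot\|_x$. We recall that $|\Ad(g)Y|_{gx}=|Y|_x$ and $\|\Ad(g)\|_x\le e^{d(gx,x)}$. The truncation of $f$ at height $H$ is $f^{[H]}=f\min(1,H/|f|)$.

\section{Proof of the main theorems}\label{s2}

\subsection{Preliminaries}

By the spectral theorem,
\begin{equation}\label{elip}
\|Y^\chi f\|_2=\sup_{t>0}t^{-1}\big\|e^{-it\chi(Y)}e^{tY}f-f\big\|_2,
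\end{equation}
and $Yf$ exists exactly when the supremum is finite. Truncation is a $1$-Lipschitz map of $\mathbb C$ which commutes with rotations. Hence
\begin{equation}\label{etrunc}
\|Y^\chi f^{[H]}\|_2\le\|Y^\chi f\|_2,\qquad N_{x,0}(|f|)\le N_{x,\chi}(f).
\end{equation}
For bounded functions the Leibniz rule gives
\begin{equation}\label{eleib}
N_{x,0}(f\bar h)\le\|f\|_\infty N_{x,\chi}(h)+\|h\|_\infty N_{x,\chi}(f).
\end{equation}

\begin{lm}\label{l2}
If $A\ge1$, $\|f_l\|_2\le1$ and $N_{x_l,\chi_l}(f_l)\le A$ for $l=1,2$, then
$$
\Big|\int f_1f_2-\int f_1\int f_2\Big|\lesssim Ae^{-\gamma d(x_1,x_2)}.
$$
\end{lm}

\begin{proof}
Consider a $K_x$-type on which the centre of $\fk_x$ acts by $i\zeta$, and which has highest weight $\varpi$ for $[\fk_x,\fk_x]$. The operator $-\sum_W(W^\chi)^2$ acts on it by a scalar which is at least $|\zeta-\chi|^2+|\varpi|^2$. Let $s\ge1$, and let $\Pi$ be the projection onto the types for which this scalar is at most $s^2$. By the Weyl dimension formula, the squares of the dimensions of these types have sum $O(s^{\dim K})$, uniformly in $\chi$. So the $K_x$-span of $\Pi f$ has dimension $O(s^n)$. Also $\|f-\Pi f\|_2\le N_{x,\chi}(f)/s$.

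Apply this to both functions, write $x_l=g_lo$, and use \eqref{eA} for the translates of the projections by $g_l^{-1}$. We obtain the bound $O(A/s+s^ne^{-\de d(x_1,x_2)})$. Now take $s=e^{\gamma d(x_1,x_2)}$.
\end{proof}

\subsection{Correlations of $K$-finite functions}

In the rest of this section we assume Theorem~\ref{t3}, with $\kappa\le1/(n+1)$.

\begin{proof}[Proof of Theorem~\ref{t1}]
Normalize $\|f_l\|_k=1$ and put $D=\prod_ld_K(f_l)$. The identity component of the centre of $K$ is a torus. Integrating against its characters, we write $f_l$ as a sum of at most $d_K(f_l)$ eigenfunctions of this torus. Each lies in the span of $Kf_l$ and has $L^k$ norm at most $1$.

Let $f$ be one of these pieces, with character $\chi$. On the span of $Kf$, the operator $W^\chi$ acts as the $[\fk_o,\fk_o]$-component of $W$. In a representation of dimension at most $D$, each weight pairs with each coroot to an integer of modulus less than $D$. So the eigenvalues of $W^\chi$ are $O(D|W|_o)$. Bernstein's inequality for the trigonometric polynomials $t\mapsto e^{-it\chi(W)}\int e^{tW}f\cdot\varphi$, with $\varphi$ in the dual of $L^k$, gives $\|W^\chi f\|_k\lesssim D|W|_o$.

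Choose one piece of each $f_l$, and let $F_l$ be its translate by $g_l$. With $x_l=g_lo$ and the translated character $\chi_l$, we have
$$
\|F_l\|_k\le1,\qquad\|W^{\chi_l}F_l\|_k\lesssim D|W|_{x_l}\quad(W\in\fk_{x_l}).
$$
Let $H\ge1$. For $l\ne l'$ put $u=|F_l-F_l^{[H]}|^{k/2}$ and $w=|F_{l'}|^{k/2}$. Then $\|u\|_2,\|w\|_2\le1$ and $\|u\|_1\le\mu(|F_l|>H)^{1/2}\le H^{-k/2}$. By \eqref{elip} and H\"older's inequality, $N_{x_l,0}(u)$ and $N_{x_{l'},0}(w)$ are $O(D)$. Therefore H\"older's inequality and Lemma~\ref{l2} give
$$
\int|F_l-F_l^{[H]}|\prod_{l''\ne l}|F_{l''}|\le\Big(\int uw\Big)^{2/k}\lesssim H^{-1}+De^{-2\gamma R/k}.
$$
Also $\|F_l-F_l^{[H]}\|_1\le H^{-1}$. Applying Theorem~\ref{t3} to the functions $F_l^{[H]}/H$, we get
$$
\Big|\int\prod_lF_l-\prod_l\int F_l\Big|\lesssim H^{-1}+De^{-2\gamma R/k}+DH^ke^{-\de_kR}.
$$
Take $H=e^{\de_kR/(k+1)}$ and sum over the at most $D$ choices of pieces. The left side of \eqref{emain} is then $O(D^2e^{-\de_kR/(k+1)})$. It is also at most $2$, so it is $O(D^{1/2}e^{-\de_kR/(4k+4)})$. Since $4k+4\le12^{k-1}$, we may take $\kappa_0=\kappa/12$.
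\end{proof}

\subsection{A density theorem}

\begin{proof}[Proof of Theorem~\ref{t2}]
Let $G$ act on $\Omega=\Gamma\backslash G$ by $g\cdot\Gamma h=\Gamma hg^{-1}$. The function $f(\Gamma h)=1_E(ho)$ is $K$-invariant and has integral $\ep'\ge\ep$. If $x_l=g_lo$, then $g_lf(\Gamma h)=1_E(hx_l)$. By Theorem A and Theorem~\ref{t1},
$$
\mu\{\Gamma h:\ hx_1,\dots,hx_k\in E\}=(\ep')^k+O\big(\ep'e^{-(\kappa_0\de)^{k-1}R}\big).
$$
This is positive when $R\ge C\log(1/\ep)$, with $C$ depending only on $G$, $k$, $C_0$ and $\de$. The last assertion follows from the last part of Theorem A.
\end{proof}

\section{Main reductions}\label{s3}

Let $\beta\in(0,1]$ be the constant in Proposition~\ref{pwave} below, which depends only on $G$. We prove Theorem~\ref{t3} with
$$
\kappa=\frac{\beta}{413\,n(n+1)}.
$$
The case $k=2$ follows from Lemma~\ref{l2}. From now on $k\ge3$, and we assume the theorem for $k-1$. We may suppose that $R$ is large in terms of $G$, $k$ and $\de$. Put
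$$
\la=e^{\de_kR},\qquad M=\la^{57/\beta},\qquad T=(\la^2M)^{1/\gamma}.
$$
Since $\de_k=\kappa\de\,\de_{k-1}$, the choice of $\kappa$ gives
\begin{equation}\label{epar}
\la^{57}\le M\le T,\qquad T^{7n}\le e^{\de_{k-1}R}\le e^{\gamma R}\le e^{R/\sqrt n}.
\end{equation}

We first smooth along the stabilizers. The operators $e^{-i\chi_l(W)}e^W$, $W\in\fk_{x_l}$, come from a representation of the universal cover of $K_{x_l}$ which is isometric on every $L^p$. Average $f_l$ under this representation against a smooth probability density supported in the ball of radius $1/\la$, whose gradient has $L^1$ norm $O(\la)$. This changes $f_l$ by at most $A/\la$ in $L^2$. It is therefore enough to bound the left side of \eqref{etech} by $O(\la^{-1})$ under the assumption
\begin{equation}\label{ereg}
\|f_l\|_\infty\le1,\qquad\|W^{\chi_l}f_l\|_\infty\lesssim\la|W|_{x_l}\quad(W\in\fk_{x_l}).
\end{equation}

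\subsection{Choice of the rotation}

\begin{lm}\label{lrot}
After relabelling $x_1,\dots,x_{k-1}$, there are a simple ideal $\fs$ of $\fg$, an element $Z\in\fs\cap\fk_{x_k}$ with $|Z|_{x_k}=1$, and a number $a\ge e^{R/\sqrt n}$ such that $|Z|_{x_l}<a$ for all $l<k$, and
\begin{equation}\label{emove}
e^{d(e^{tZ}x_1,x_1)}\gtrsim a|t|\qquad\text{for }|t|\le c(G).
\end{equation}
\end{lm}

\begin{proof}
Write $|\cdot|=|\cdot|_{x_k}$, let $\theta$ be the Cartan involution at $x_k$, and let $x_l=e^{V_l}x_k$ with $V_l\in\fp_{x_k}$. Then $|Y|_{x_l}=|e^{-\ad V_l}Y|$. The operator $\ad V_l$ is symmetric, anticommutes with $\theta$, and preserves each simple ideal. The squares of its eigenvalues sum to $|V_l|^2=d(x_l,x_k)^2$.

Let $\nu$ be the largest eigenvalue of any of these operators, and relabel so that it belongs to $V=V_1$. Then $\nu\ge|V|/\sqrt n$. Choose a unit eigenvector $Y_0$ for $\nu$ in a simple ideal $\fs$, and put
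$$
Z=(Y_0+\theta Y_0)/\sqrt2,\qquad a=e^\nu.
$$
We have $|Y|_{x_l}\le a|Y|$ for all $Y$ and $l<k$. The inequality is strict for $Y=Z$, because a $\theta$-fixed vector is not an eigenvector for a nonzero eigenvalue.

Next, $|V|_{x_1}=|V|$, and $[Z,V]=\nu(\theta Y_0-Y_0)/\sqrt2$ has $|\cdot|_{x_1}$-norm at least $a|V|/\sqrt{2n}$. The remainder $\Ad(e^{tZ})V-V-t[Z,V]$ has $|\cdot|$-norm $O(t^2|V|)$, and hence $|\cdot|_{x_1}$-norm $O(at^2|V|)$. So $1+\|\Ad(e^{tZ})\|_{x_1}\gtrsim a|t|$ for small $t$, which gives \eqref{emove}.
\end{proof}

By the induction hypothesis, replacing $f_1$ by $f_1-\int f_1$ changes the difference in \eqref{etech} by $O(\la e^{-\de_{k-1}R})=O(\la^{-1})$. Taking the mean commutes with $W^{\chi_1}$, so \eqref{ereg} is preserved after division by $2$. We may thus assume that $\int f_1=0$. With
$$
\Lambda(h_1,\dots,h_{k-1})=\int f_k\,h_1\cdots h_{k-1},
$$
our goal is now
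\begin{equation}\label{egoal}
|\Lambda(f_1,\dots,f_{k-1})|\lesssim\la^{-1}.
\end{equation}

For $l<k$, let $a_l=|Z^\fp|_{x_l}$, where the decomposition is taken at $x_l$. We may assume that every $a_l$ is positive. Indeed, $a_1>0$ by \eqref{emove}. The set $\{x:Z\in\fk_x\}$ is the zero set of a nonzero Killing field, so it has empty interior. For $1<l<k$ we can therefore make $a_l$ positive by translating $(x_l,\chi_l,f_l)$ by an element close to the identity. This changes $\Lambda$ arbitrarily little and preserves \eqref{ereg} and $|Z|_{x_l}<a$. The distances remain at least $R-1$, which affects only the constants.

Let $m_l$ be the norm of $\chi_l|_\fs$ with respect to $|\cdot|_{x_l}$, and put
$$
b=\max\big(a,\ a_1\sqrt{m_1},\ \dots,\ a_{k-1}\sqrt{m_{k-1}}\big).
$$

\subsection{Multiplicative derivatives}

Write $N_l=N_{x_l,\chi_l}$ and $\fq_l=\fp_{x_l}\cap\fs$. Since $\fs$ is simple and noncompact, $\fq_l$ is an irreducible $K_{x_l}$-module of dimension at least two, and $[\fq_l,\fq_l]=\fk_{x_l}\cap\fs$. Let $\nabla_lh=(Ph)_P$, where $P$ runs over an orthonormal basis of $\fq_l$.

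We call $h$ \emph{differentiable at $x_l$} if $N_l(h)$ and $\|\nabla_lh\|_2$ are finite. Such an $h$ is a $C^1$ vector for the connected group with Lie algebra $\fk_{x_l}+\fs$. For $Y$ in this algebra,
\begin{equation}\label{eder}
\|Y^{\chi_l}h\|_2\le|Y^\fk|_{x_l}N_l(h)+|Y^\fp|_{x_l}\|\nabla_lh\|_2.
\end{equation}

\begin{lm}\label{lshift}
Let $h$ be differentiable at $x_l$ and let $t\ge0$. Then
$$
N_l(e^{tZ}h)\lesssim(1+tb)^{n+2}\big(\|h\|_2+N_l(h)+ta_l\|\nabla_lh\|_2\big).
$$
If $tb\le1$, the same holds with $Z$ replaced by its component $Z^\fp$ at $x_l$.
\end{lm}

\begin{proof}
We work at $x_l$ and write $\chi=\chi_l$. Let $Y$ be $Z$ or $Z^\fp$, and let $q=\sup_{0\le s\le t}\|\Ad(e^{-sY})\|_{x_l}$. We claim that $q\lesssim(1+ta)^n$. This is clear if $ta\le1$. In the remaining case $Y=Z$, and $\ad Z$ has imaginary spectrum and norm $O(a)$. In a suitable orthonormal basis of $\fg\otimes\mathbb C$ it is the sum of an imaginary diagonal matrix and a strictly upper triangular matrix. The iterated Duhamel expansion in the triangular part stops after $n$ terms, and the claim follows.

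For a unit vector $W\in\fk_{x_l}$ put $W_s=\Ad(e^{-sY})W\in\fk_{x_l}+\fs$. Then
$$
W^\chi e^{tY}h=e^{tY}\big(W_t^\chi h+i\chi(W_t-W)h\big).
$$
From $\frac d{ds}W_s=-[Y,W_s]$ we get
$$
\frac d{ds}W_s^\fp=-[Y^\fk,W_s^\fp]-[Y^\fp,W_s^\fk],\qquad\frac d{ds}\chi(W_s)=-\chi([Y^\fp,W_s^\fp]).
$$
Since $\ad Y^\fk$ is skew and $W_0^\fp=0$, the first equation gives $|W_s^\fp|\lesssim qsa_l$. The second then gives $|\chi(W_t-W)|\lesssim qm_lt^2a_l^2\le q(tb)^2$. We conclude by \eqref{eder}.
\end{proof}

For $\tau>0$ define
$$
[h]_\tau=\frac1{\tau^2}\int_0^\tau\!\!\int_0^\tau|\langle e^{tZ}h,e^{sZ}h\rangle|\,dt\,ds.
$$
Suppose that $\|u\|_2,\|h\|_2\le1$ and $\omega\in\bbr$. By invariance of $\mu$,
$$
\int uh=\int e^{tZ}u\cdot e^{tZ}h=e^{i\omega t}\int u\cdot e^{tZ}h+O\big(t\|(Z-i\omega)u\|_2\big).
$$
Averaging over $t\in[0,\tau]$ and applying the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{ecs}
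\Big|\int uh\Big|\lesssim[h]_\tau^{1/2}+\tau\|(Z-i\omega)u\|_2.
\end{equation}

\begin{lm}\label{lcs}
Let $A'\ge1$. Suppose that $\|h_l\|_\infty\le1$ and $N_l(e^{tZ}h_l)\le A'$ for all $l<k$ and $0\le t\le\tau$. Then
$$
|\Lambda(h_1,\dots,h_{k-1})|\lesssim\la\tau+\Big(\min_l[h_l]_\tau+A'e^{-\de_{k-1}R}\Big)^{1/2}.
$$
\end{lm}

\begin{proof}
Apply \eqref{ecs} with $u=f_k$, $\omega=\chi_k(Z)$ and $h=h_1\cdots h_{k-1}$. By \eqref{eleib}, the functions $e^{tZ}h_l\cdot\overline{e^{sZ}h_l}$ are bounded by $1$ and have $N_{x_l,0}\le2A'$. The induction hypothesis therefore gives
$$
\langle e^{tZ}h,e^{sZ}h\rangle=\prod_{l<k}\langle e^{tZ}h_l,e^{sZ}h_l\rangle+O(A'e^{-\de_{k-1}R}).
$$
Each factor has modulus at most $1$, and the lemma follows.
\end{proof}

\subsection{Frequency decomposition}

Let $\Delta_l=\sum_PP^2$, with $P$ as above. Since $\fq_l$ generates $\fs$, this is a sub-Laplacian of the simple factor with Lie algebra $\fs$. Averaging translates against its heat kernel defines a symmetric semigroup on $L^2(\Omega)$, whose generator we also denote by $\Delta_l$. Put $S_{l,r}=e^{r^2\Delta_l}$. We use the following standard facts; see \cite[Section IV.4]{Rob} and \cite[Chapter V]{VSC}.
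\begin{itemize}
\item The operator $S_{l,r}$ is a contraction on every $L^p$, preserves integrals, and commutes with $K_{x_l}$.
\item If $h$ is differentiable at $x_l$, or lies in the range of $S_{l,r}$, then $\|\nabla_lh\|_2=\|(-\Delta_l)^{1/2}h\|_2$.
\item For $0<r\le1$, the horizontal gradient of the heat kernel at time $r^2$ has $L^1$ norm $O(1/r)$. Thus $\|\nabla_lS_{l,r}f\|_\infty\lesssim r^{-1}\|f\|_\infty$.
\end{itemize}

We choose the scales at the different points so that they correspond to the same angle of rotation. For $j\ge0$ let
$$
\rho_j=\frac{2^{-j}}{Mb},\qquad r_{l,j}=a_l\rho_j,\qquad f_{l,j}=S_{l,r_{l,j}}f_l,\qquad v_{l,j}=f_{l,j}-f_{l,j-1},
$$
where $f_{l,-1}=0$. Note that $r_{l,j}\le2^{-j}/M$ and $a\la\le\rho_j^{-1}$. So \eqref{ereg} gives
\begin{equation}\label{eflj}
\|f_{l,j}\|_\infty\le1,\quad N_l(f_{l,j})\lesssim\la,\quad a_l\|\nabla_lf_{l,j}\|_\infty+\|Z^{\chi_l}f_{l,j}\|_\infty\lesssim\rho_j^{-1}.
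\end{equation}

We say that $v$ has \emph{size $\alpha$ at $(l,j)$} if
$$
\|v\|_2\le\alpha,\qquad N_l(v)\le\la\alpha,\qquad r_{l,j}\|\nabla_lv\|_2\le\alpha.
$$
We call it a \emph{wave} of size $\alpha$ if moreover
\begin{equation}\label{ewave}
|\langle v,u\rangle|\le\alpha\,r_{l,j}\|\nabla_lu\|_2\qquad\text{for all $u$ differentiable at $x_l$.}
\end{equation}

\begin{lm}\label{lsq}
There are $\alpha_{l,j}>0$ with $\sum_{j\ge0}\alpha_{l,j}^2\lesssim1$ such that $v_{l,j}$ has size $\alpha_{l,j}$ at $(l,j)$, and is a wave of this size when $j\ge1$.
\end{lm}

\begin{proof}
For $j=0$ use \eqref{eflj}. For $j\ge1$ we have $v_{l,j}=\psi(\mathcal D)f_l$, where $\mathcal D=-r_{l,j}^2\Delta_l$ and $\psi(s)=e^{-s}-e^{-4s}$. The four required inequalities hold as soon as
$$
\alpha_{l,j}^2\ge\sum_{p=-1}^1\|\mathcal D^{p/2}\psi(\mathcal D)f_l\|_2^2+\la^{-2}\sum_W\|\psi(\mathcal D)W^{\chi_l}f_l\|_2^2.
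$$
For $p\in\{-1,0,1\}$ the sum $\sum_{j\in\mathbb Z}(4^{-j}s)^p\psi(4^{-j}s)^2$ is bounded uniformly in $s>0$. The spectral theorem and \eqref{ereg} complete the proof.
\end{proof}

As $J\to\infty$, the functions $f_{l,J}=\sum_{j\le J}v_{l,j}$ stay bounded and converge to $f_l$ in $L^2$. Expand $\Lambda(f_{1,J},\dots,f_{k-1,J})$ by multilinearity. The term in which every $j$ is zero is
$$
\Lambda_\low=\Lambda(f_{1,0},\dots,f_{k-1,0}).
$$
Order the pairs $(l,j)$ first by $j$ and then by $l$. Group the other terms according to their largest pair $(l,j)$ and their second largest pair $(l',j')$. Thus $l\ne l'$, $j\ge1$ and $0\le j'\le j$. The sum of each group is
$$
\Lambda_{l,j,l',j'}=\int f_k\,v_{l,j}\,v_{l',j'}\,F,
$$
where $F$ is a product, over $l''\notin\{l,l',k\}$, of functions equal to $f_{l'',j'}$ or $f_{l'',j'-1}$. Let $\Lambda_\high$ be the sum of all these groups.

\begin{prop}\label{plow}
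We have $|\Lambda_\low|\lesssim\la^{-1}$.
\end{prop}

\begin{prop}\label{phigh}
We have $|\Lambda_{l,j,l',j'}|\lesssim\la^{-1}2^{-\beta(j-j')/12}\alpha_{l,j}\alpha_{l',j'}$.
\end{prop}

By Lemma~\ref{lsq} and the Cauchy--Schwarz inequality, Proposition~\ref{phigh} shows that $\Lambda_\high$ converges absolutely and is $O(\la^{-1})$. The two propositions thus imply \eqref{egoal}, and hence Theorem~\ref{t3}.

\section{Estimate for $\Lambda_\low$}\label{s4}

In this section we prove Proposition~\ref{plow}. Put $h_l=f_{l,0}$. For $0\le t\le T^3/b$, Lemma~\ref{lshift} and \eqref{eflj} give
$$
N_l(e^{tZ}h_l)\lesssim T^{3n+6}(\la+T^3M)\lesssim T^{3n+10}.
$$
By \eqref{epar}, $T^{3n+10}e^{-\de_{k-1}R}\le\la^{-2}$ and $\la T^3/b\le\la^{-1}$. In view of Lemma~\ref{lcs}, it suffices to find $l<k$ and $\tau\le T^3/b$ with
\begin{equation}\label{elow}
[h_l]_\tau\lesssim\la^{-2}.
\end{equation}

\subsection{Small characters}

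Suppose that $b\le T^2a$, and take $\tau=T/a$. The function $h_1$ has mean zero. Apply Lemma~\ref{l2} to $e^{tZ}h_1$ at the point $e^{tZ}x_1$, with the translated character, and to $\overline{h_1}$ at $x_1$, with the character $-\chi_1$. By \eqref{emove},
$$
|\langle e^{tZ}h_1,h_1\rangle|\lesssim\la(a|t|)^{-\gamma}\qquad(|t|\le\tau).
$$
Since $\gamma\le\frac14$, we get $[h_1]_\tau\lesssim\la T^{-\gamma}\le\la^{-2}$.

\subsection{Large characters}

Suppose that $b>T^2a$. Then $b=a_l\sqrt{m_l}$ for some $l$, and $m_l\ge1$. We work at $x_l$ and write $h,\chi,m,\fq$ for $h_l,\chi_l,m_l,\fq_l$. Take $\tau=T/b$, so that $\tau a\le1/T$.

Define an operator $\mathcal J$ on $\fq$ by $\langle\mathcal JP,Q\rangle=\chi([P,Q])$. It commutes with $K_{x_l}$, so $\mathcal J^*\mathcal J$ is a scalar by irreducibility. Since $[\fq,\fq]=\fk_{x_l}\cap\fs$, we have $\|\mathcal J\|\gtrsim m$. Hence there is a unit vector $Q\in\fq$ with $\chi([Z^\fp,Q])\gtrsim ma_l$.

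Put $Q_t=\Ad(e^{-tZ})Q$. For $|t|\le\tau$ we have $Q_t=Q+O(1/T)$, and so
$$
\frac d{dt}\chi(Q_t)=-\chi([Z^\fp,Q_t^\fp])=-\chi([Z^\fp,Q])+O(ma_l/T).
$$
As $\chi(Q)=0$ and $T$ is large, $|\chi(Q_t)|\gtrsim ma_l|t|$. Now
$$
-\langle e^{tZ}h,Qh\rangle=\langle Qe^{tZ}h,h\rangle=\langle e^{tZ}Q_t^\chi h,h\rangle+i\chi(Q_t)\langle e^{tZ}h,h\rangle.
$$
By \eqref{eder} and \eqref{eflj}, both $\|Qh\|_2$ and $\|Q_t^\chi h\|_2$ are $O(\la+Mb/a_l)=O(M\sqrt m)$. Therefore
$$
|\langle e^{tZ}h,h\rangle|\lesssim\min\Big(1,\frac M{b|t|}\Big)\le M(b|t|)^{-\gamma}.
$$
It follows that $[h]_\tau\lesssim MT^{-\gamma}=\la^{-2}$. This proves \eqref{elow} in both cases.

\section{Estimate for $\Lambda_\high$}\label{s5}

\subsection{Decorrelation of a wave}

We first show that a wave is nearly orthogonal to most of its translates by many wavelengths. No spectral gap is used here.

\begin{prop}\label{pwave}
There is $\beta=\beta(G)\in(0,1]$ such that, if $v$ is a wave of size $1$ at $(l,j)$ and $1\le L\le(2^jM)^{1/3}$, then
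$$
[v]_{L\rho_j}\lesssim\la L^{-\beta}.
$$
\end{prop}

In this subsection we work at $x=x_l$ and drop the index $l$ from $\chi_l$, $m_l$, $\fq_l$ and $\nabla_l$. Let $p=\dim\fq$. We need a sublevel set estimate.

\begin{lm}\label{lsub}
For a unit vector $P\in\fq$ and $\sigma=(\sigma_0,\dots,\sigma_p)\in K_x^{p+1}$, put $P_e=\Ad(\sigma_e)P$ and
$$
\Phi_P(\sigma)=\det(P_1-P_0,\dots,P_p-P_0).
$$
There is $c=c(G)\in(0,1]$ such that, for all $P$ and all $\eta>0$, the set $\{|\Phi_P|\le\eta\}$ has Haar measure $O(\eta^c)$.
\end{lm}

\begin{proof}
By homogeneity we may take $x=o$. The differences of points of the orbit of $P$ span a nonzero invariant subspace, which must be $\fq$. So the real analytic function $\Phi_P$ is not identically zero on the connected manifold $K^{p+1}$. At each point, some directional derivative of $\Phi_P$ in a chart, of some order $s\ge0$, is therefore nonzero. It stays bounded away from zero for nearby $(P,\sigma)$, and finitely many such neighbourhoods cover the compact set of all $(P,\sigma)$.

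If $s=0$, the sublevel set misses the neighbourhood when $\eta$ is small. If $s\ge1$, we use Fubini's theorem and the van der Corput lemma (see \cite{CCW}): a real function $\phi$ with $|\phi^{(s)}|\ge1$ on an interval satisfies $|\{|\phi|\le\eta\}|\le C_s\eta^{1/s}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pwave}]
Put $r=r_{l,j}$, $\tau=L\rho_j$, $\ell=Lr=\tau a_l$ and $P=Z^\fp/a_l$. The bound on $L$ gives
\begin{equation}\label{esmall}
\tau b\le L^{-2},\qquad\ell\le1,\qquad\ell^2\le r,\qquad m\ell^2\le1.
\end{equation}

\emph{Step 1: replacing $Z$ by $Z^\fp$.} For $0\le t\le\tau$, Duhamel's formula and Lemma~\ref{lshift} give
$$
\|e^{-it\chi(Z)}e^{tZ}v-e^{tZ^\fp}v\|_2\le\int_0^t\|(Z^\fk)^\chi e^{sZ^\fp}v\|_2\,ds\lesssim\tau a(\la+L)\lesssim\la/L.
$$
So it is enough to bound the mean of $|\langle e^{tP}v,e^{sP}v\rangle|$ over $t,s\in[0,\ell]$. For $\omega\in\bbr$ and a unit vector $Q\in\fq$, let
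$$
U_{Q,\omega}=\frac1\ell\int_0^\ell e^{-i\omega t}e^{tQ}\,dt.
$$
If $\nu_v$ is the spectral measure of $v$ for the group $e^{tP}$, then
$$
\frac1{\ell^2}\int_0^\ell\!\!\int_0^\ell|\langle e^{tP}v,e^{sP}v\rangle|^2\,dt\,ds=\int\|U_{P,\omega}v\|_2^2\,d\nu_v(\omega).
$$
Since $\nu_v$ has mass at most $1$, it remains to prove
\begin{equation}\label{eU}
\|U_{P,\omega}v\|_2\lesssim\la L^{-\beta}\qquad\text{uniformly in }\omega.
\end{equation}

\emph{Step 2: averages in $p+1$ directions.} Fix $\omega$, and put $B_Q=U_{Q,\omega}^*U_{Q,\omega}$. This is a positive contraction with $\|(Q-i\omega)B_Q\|\le2/\ell$. With $P_0,\dots,P_p$ as in Lemma~\ref{lsub}, let $B_\sigma=B_{P_0}\cdots B_{P_p}$. We claim that
\begin{equation}\label{eB}
\|(P_e-i\omega)B_\sigma v\|_2\lesssim\la/\ell\qquad(0\le e\le p).
\end{equation}

Any product of consecutive factors of $B_\sigma$ is an average of operators $zg$, where $|z|=1$ and $\Ad(g)=1+O(\ell)$, with $g$ in the simple factor. By \eqref{eder} and \eqref{esmall},
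$$
\|Yv\|_2\le(\la+r^{-1}+m)|Y|\le3\la\ell^{-2}|Y|\qquad(Y\in\fs).
$$
The same bound thus holds, up to a constant, for $w=B_{P_e}\cdots B_{P_p}v$. For $g$ as above,
$$
(P_e-i\omega)gw=g(P_e-i\omega)w+g\big(\Ad(g^{-1})P_e-P_e\big)w.
$$
The first term has norm at most $2/\ell$, and the second has norm $O(\ell\cdot\la\ell^{-2})$. This proves \eqref{eB}.

Subtracting, we get $\|(P_e-P_0)B_\sigma v\|_2\lesssim\la/\ell$. If $|\Phi_P(\sigma)|\ge\eta$, then Cramer's rule gives $\|\nabla B_\sigma v\|_2\lesssim\la/(\eta\ell)$. The function $B_\sigma v$ is differentiable at $x$, so \eqref{ewave} yields
\begin{equation}\label{egood}
|\langle B_\sigma v,v\rangle|\lesssim\frac\la{\eta L}.
\end{equation}

\emph{Step 3: averaging over $K_x$.} Let $\mathcal B=\int_{K_x}B_{\Ad(\sigma_0)P}\,d\sigma_0$, so that $\mathcal B^{p+1}$ is the mean of $B_\sigma$. Use \eqref{egood} with $\eta=L^{-1/2}$, and the trivial bound on the sublevel set. By Lemma~\ref{lsub}, $\langle\mathcal B^{p+1}v,v\rangle\lesssim\la L^{-c/2}$. Since $\mathcal B\ge0$ and $\|v\|_2\le1$, H\"older's inequality gives
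$$
\int_{K_x}\|U_{P,\omega}\sigma_0^{-1}v\|_2^2\,d\sigma_0=\langle\mathcal Bv,v\rangle\le\langle\mathcal B^{p+1}v,v\rangle^{1/(p+1)}\lesssim\la L^{-c/(2n)}.
$$
Put $\ep=\|U_{P,\omega}v\|_2\le1$. Because $N_l(v)\le\la$, the integrand is at least $\ep^2/4$ when $\sigma_0=e^W$ with $|W|\le\ep/(2\la)$. This set has measure $\gtrsim(\ep/\la)^n$. Hence $\ep^{n+2}\lesssim\la^{n+1}L^{-c/(2n)}$, and \eqref{eU} holds with $\beta=c/(2n(n+2))$.
\end{proof}

\subsection{Separated scales}

We turn to Proposition~\ref{phigh}. Put
$$
v=v_{l,j}/\alpha_{l,j},\qquad w=v_{l',j'}/\alpha_{l',j'},\qquad I=\int f_k\,v\,w\,F.
$$
Thus $v$ is a wave of size $1$ at $(l,j)$, and $w$ has size $1$ at $(l',j')$. The proposition follows by taking the geometric mean of the two bounds
\begin{equation}\label{etwo}
|I|\lesssim\la\,2^{-\beta(j-j')/6}\qquad\text{and}\qquad|I|\lesssim\la^{-3}.
\end{equation}

For the first bound, let $u=f_kwF$, and let $\omega$ be the sum of $\chi_{l''}(Z)$ over all $l''\in\{1,\dots,k\}\setminus\{l\}$. By \eqref{eder}, $\|Z^{\chi_{l'}}w\|_2\lesssim\rho_{j'}^{-1}$. The other factors of $u$ satisfy the corresponding bound in $L^\infty$, by \eqref{ereg} and \eqref{eflj}. Hence $\|u\|_2\le1$ and $\|(Z-i\omega)u\|_2\lesssim\rho_{j'}^{-1}$. Take $L=2^{(j-j')/3}$ and $\tau=L\rho_j$. Then \eqref{ecs} and Proposition~\ref{pwave} give
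$$
|I|\lesssim(\la L^{-\beta})^{1/2}+L^{-2}\lesssim\la\,2^{-\beta(j-j')/6}.
$$

\subsection{A bound uniform in the scales}

To prove the second bound in \eqref{etwo} we use Lemma~\ref{lcs}, which requires bounded functions. Truncation may destroy \eqref{ewave}, so we remove the low frequencies again after truncating. Let $H=\la^3$, $r=r_{l,j}$ and $S=S_{l,Hr}$, and put
$$
\tilde v=(1-S)v^{[H]},\qquad\tilde w=w^{[H]}.
$$
The operator $1-S$ is a contraction on $L^2$ which commutes with $\Delta_l$ and $K_{x_l}$. By \eqref{etrunc}, $\tilde v$ has size $1$ at $(l,j)$ and $\tilde w$ has size $1$ at $(l',j')$. Since $1-e^{-s}\le\sqrt s$, we also have
$$
|\langle\tilde v,u\rangle|\le\|(1-S)u\|_2\le Hr\|\nabla_lu\|_2
$$
for all $u$ differentiable at $x_l$. So $\tilde v/(2H)$ is a wave of size $1$, and it is bounded by $1$.

We next estimate the error. By \eqref{ewave},
$$
\|Sv\|_2^2=\langle v,S^2v\rangle\le r\|\nabla_lS^2v\|_2\le H^{-1}\|Sv\|_2,
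$$
so $\|Sv\|_2\le H^{-1}$. Also $\|v-v^{[H]}\|_1\le H^{-1}$. From $v-\tilde v=(1-S)(v-v^{[H]})+Sv$ we get $\|v-\tilde v\|_1\le3H^{-1}$. Likewise $\|w-\tilde w\|_1\le H^{-1}$.

These errors need not be small in $L^2$, but they are attached to the distant points $x_l$ and $x_{l'}$. By \eqref{etrunc}, each of $|v-\tilde v|$, $|\tilde v|$, $|w|$ and $|w-\tilde w|$ has $L^2$ norm $O(1)$, and has $N_{x,0}=O(\la)$ at its point $x$. Lemma~\ref{l2} therefore gives
\begin{equation}\label{eerr}
\int|vw-\tilde v\tilde w|\le\int|v-\tilde v||w|+\int|\tilde v||w-\tilde w|\lesssim H^{-1}+\la e^{-\gamma R}\lesssim\la^{-3}.
\end{equation}

Finally, take $h_l=\tilde v/(2H)$ and $h_{l'}=\tilde w/H$, and let the other $h_{l''}$ be the factors of $F$. Since $j'\le j$, every one of these $k-1$ functions satisfies
$$
N_{l''}(h_{l''})\lesssim\la,\qquad a_{l''}\|\nabla_{l''}h_{l''}\|_2\lesssim\rho_j^{-1}.
$$
Let $L=M^{1/3}$ and $\tau=L\rho_j$, so that $\tau b\le1$. By Lemma~\ref{lshift}, the hypothesis of Lemma~\ref{lcs} holds with $A'\lesssim\la+L\lesssim M$. By Proposition~\ref{pwave}, $[h_l]_\tau\lesssim\la M^{-\beta/3}=\la^{-18}$. Using \eqref{epar}, we conclude that
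$$
\Big|\int f_k\,\tilde v\,\tilde w\,F\Big|\lesssim H^2\Big(\frac\la a+\big(\la^{-18}+Me^{-\de_{k-1}R}\big)^{1/2}\Big)\lesssim\la^{-3}.
$$
Together with \eqref{eerr}, this gives the second bound in \eqref{etwo}. Proposition~\ref{phigh} follows, and with it Theorem~\ref{t3}. \qed

\appendix

\section{Some examples}

\subsection{The exponent $k$ in Theorem~\ref{t1}}

Let $G=\mathrm{SL}_2(\bbr)$ and $\Omega=\mathrm{SL}_2(\mathbb Z)\backslash G$. Let $f$ be the indicator function of the part of the modular surface above height $y\ge1$. It is $K$-invariant and has integral $3/(\pi y)$.

Fix $g_1,\dots,g_k$. There is $C'$, depending on these elements, such that if one point of a copy of $(g_lo)_l$ lies above height $C'y$, then all its points lie above height $y$. So for large $y$ the left side of \eqref{emain}, with all $f_l=f$, is at least a constant multiple of $1/y$. For $p<k$, however, $\|f\|_p^k=o(1/y)$. Thus \eqref{emain} fails with $L^p$ in place of $L^k$.

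\subsection{The threshold in Theorem~\ref{t2}}

We argue as in \cite[Section 1.2]{BEG}. Let $E$ be the $\eta$-neighbourhood of $\Gamma o$. For small $\eta$, its density $\ep$ is comparable to $\eta^{\dim X}$. Every distance between two points of $E$ is within $2\eta$ of the distance from $o$ to a point of $\Gamma o$. At most $C_1e^{C_1R}$ of the latter distances are below $R+2$, where $C_1$ depends on $G$ and $\Gamma$. If $\eta=e^{-C_1R}/(8C_1)$, then $E$ misses some distance in $[R,R+1]$. Since $R$ is comparable to $\log(1/\ep)$, the threshold cannot be $o(\log(1/\ep))$, even for $k=2$.

\end{document}
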